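\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist{nolistsep}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}

\title{\bfseries Interpolation sets for smooth dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A set $S\subset\N$ is an interpolation set for a class of systems if arbitrary bounded data on $S$ can be read off along an orbit of some system in the class. The known descriptions of these sets for minimal and strictly ergodic systems rest on symbolic constructions. We describe them for $C^\infty$ diffeomorphisms of one fixed closed manifold:
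\begin{itemize}
\item strictly ergodic diffeomorphisms of zero entropy interpolate all bounded functions on $S$ if and only if $S$ has zero Banach density;
\item minimal diffeomorphisms interpolate all finitely valued functions on $S$ if and only if $S$ is not piecewise syndetic.
\end{itemize}
In particular, a smooth strictly ergodic system of zero entropy can behave arbitrarily along the primes and the squares. By a separate argument, the prime number theorem and the polynomial Sarnak conjecture fail even for such systems that are real-analytic and preserve volume.
\end{abstract}

\tableofcontents

\section{Introduction}

How much of a single orbit can be prescribed at a sparse set of times? While answering a question of Furstenberg, Glasner and Weiss \cite{GW} showed that every $0$--$1$ sequence on a set that is not piecewise syndetic extends to a sequence with minimal orbit closure. Pavlov \cite{P2} proved that on a set of zero Banach density the extension can also be given zero entropy. Koutsogiannis, Le, Moreira, Pavlov and Richter \cite{KLMPR} developed these results into a classification, based on the following notions.

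\begin{Definition}
Let $\mathcal C$ be a class of topological dynamical systems. We say that $\mathcal C$ \emph{interpolates} $f\colon S\to\C$ if there are $(X,T)\in\mathcal C$, a point $x$ with dense forward orbit, and $\Phi\in C(X)$ such that $\Phi(T^nx)=f(n)$ for all $n\in S$. The set $S$ is an \emph{interpolation set} for $\mathcal C$ if this holds for all bounded $f$. It is a \emph{weak interpolation set of order $K$} if this holds for all $f\colon S\to\{1,\dots,K\}$.
\end{Definition}

Interpolation is the extreme failure of equidistribution along $S$, so it bears on two problems from number theory. One asks which uniquely ergodic systems satisfy a \emph{prime number theorem}, meaning that the averages of $\Phi(T^px)$ over primes $p\le N$ converge for all $x$ and all continuous $\Phi$. The other is Eisner's \emph{polynomial Sarnak conjecture} \cite{E}, which predicted for minimal systems of zero entropy that
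\[
\frac1N\sum_{n\le N}\mu(n)\,\Phi(T^{P(n)}x)\longrightarrow0
\]
for every polynomial $P\colon\N\to\N$, where $\mu$ is the M\"obius function.

Both statements fail in general \cite{P1,KLR,LS,P2}. However, the counterexamples known to us use subshifts or maps that are only required to be continuous, and regularity is known to help. Nilsystems satisfy the polynomial conjecture \cite{GT}. Kanigowski, Lema\'nczyk and Radziwi\l\l\ \cite{KLR} proved a prime number theorem for all uniquely ergodic analytic skew products on $\T^2$, and showed that it can fail for continuous ones. This raises the question of whether smoothness restricts the behavior of orbits along sparse sets. We show that $C^\infty$ smoothness imposes no restriction on interpolation by minimal or strictly ergodic systems, other than finiteness of entropy.

Throughout, $X$ is a fixed closed connected manifold of dimension $7$, defined in Section~\ref{sec:min}.

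\subsection{Strictly ergodic diffeomorphisms of zero entropy}

\begin{Theorem}\label{thm:se}
For $S\subset\N$, the following are equivalent:
\begin{enumerate}
\item $S$ is an interpolation set for $C^1$ maps of compact manifolds.
\item $S$ is a weak interpolation set of all orders for uniquely ergodic $C^1$ maps of compact manifolds.
\item $S$ is an interpolation set for strictly ergodic $C^\infty$ diffeomorphisms of $X$ with zero entropy.
\item $d^*(S)=0$.
\end{enumerate}
When these conditions hold, a single diffeomorphism as in {\rm(3)} interpolates all bounded functions on $S$.
\end{Theorem}

This contains the existence statement of \cite[Theorem 1.9]{KLMPR}, where the system is a subshift over a compact alphabet.

\subsection{Minimal diffeomorphisms}

\begin{Theorem}\label{thm:min}
For $S\subset\N$, the following are equivalent:
\begin{enumerate}
\item $S$ is a weak interpolation set of order $2$ for minimal systems.
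\item $S$ is a weak interpolation set of all orders for totally minimal $C^\infty$ diffeomorphisms of $X$.
\item $S$ is not piecewise syndetic.
\end{enumerate}
\end{Theorem}

Sets that are not piecewise syndetic can have density arbitrarily close to $1$. Thus one minimal diffeomorphism can reproduce every binary sequence outside a fixed set of small density. Weak and strong interpolation coincide for general minimal systems \cite[Theorem 1.5]{KLMPR}. Theorems~\ref{thm:se} and~\ref{thm:min} show that they differ for smooth ones.

Both theorems come from the following statement.

\begin{Theorem}\label{thm:main}
Suppose $S\subset\N$ is not piecewise syndetic, and let $K\in\N$. There are a totally minimal $C^\infty$ diffeomorphism $T$ of $X$ and pairwise disjoint compact sets $D_1,\dots,D_K\subset X$ such that for every $f\colon S\to\{1,\dots,K\}$ some $x\in X$ satisfies
\[
T^nx\in D_{f(n)}\qquad\text{for all }n\in S.
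\]
If $d^*(S)=0$, then $T$ can also be taken uniquely ergodic and of zero entropy.
\end{Theorem}

\subsection{Primes, squares and real-analytic systems}

The primes and the squares have zero Banach density. Taking a smooth function that is constant on each $D_a$ gives the following.

\begin{Corollary}
There are a strictly ergodic $C^\infty$ diffeomorphism $T$ of $X$ with zero entropy and $\Phi\in C^\infty(X)$ such that every function from the primes and squares to $\{-1,0,1\}$ has the form $n\mapsto\Phi(T^nx)$. In particular, for some $x$ the averages of $\Phi(T^px)$ over primes diverge and $\Phi(T^{n^2}x)=\mu(n)$ for all $n$.
\end{Corollary}

We do not obtain exact interpolation in the real-analytic category. We do obtain an asymptotic form, which suffices for the two problems above. Call an increasing sequence $(s_n)$ in $\N$ \emph{spread out} if $\{n:s_{n+1}-s_n\le C\}$ has density zero for every $C$. The squares are spread out, and so are the primes, by Brun's sieve.

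\begin{Theorem}\label{thm:an}
Let $\Gamma<\SL$ be a cocompact lattice, and let $\Phi$ be a continuous real function on $\SL/\Gamma$ with minimum $-1$ and maximum $1$. Fix countably many pairs, each consisting of a spread out sequence $(s_n)$ and a sequence of signs $(\eps_n)$. There is a real-analytic, volume-preserving, strictly ergodic diffeomorphism of zero entropy
\[
T(\theta,y)=(\theta+\alpha,A(\theta)y)\qquad\text{of }\ \T\times\SL/\Gamma,
\]
and a point $x$, such that for each of the given pairs
\[
\liminf_{N\to\infty}\frac1N\sum_{n\le N}\bigl|\Phi(T^{s_n}x)-\eps_n\bigr|=0.
\]
Here $\Phi$ is regarded as a function of $y$.
\end{Theorem}

For the primes with the two constant sign sequences, the averages have upper limit $1$ and lower limit $-1$. For the squares with $\eps_n=\mu(n)$ at squarefree $n$, the correlation with $\mu$ has upper limit $6/\pi^2$. Hence the theorem of \cite{KLR} becomes false when the group acting on the fibre is $\SL$ instead of the circle.

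\subsection{The method}

A subshift embedded in a horseshoe acts as a tape on which $f$ can be written. In a minimal system, every orbit must leave the horseshoe for arbitrarily long periods, which we call windows. The symbolic constructions in \cite{GW,P2,KLMPR} put the analogous interruptions into gaps of $S$ by hand. In a diffeomorphism the windows are dictated by the dynamics, while the gaps of $S$ may be quite irregular. We therefore let the tape control the speed of a flow. Additional letters on the tape move every window, at every scale, into a gap of $S$. When $d^*(S)=0$, so few letters are needed that unique ergodicity and zero entropy survive.

The construction uses several known ideas. Section~\ref{sec:tape} adapts Wilson's plug and its mirror symmetry \cite{Wil}. Lin and Tian \cite{LT} have recently embedded Cantor systems in smooth diffeomorphisms with control over the entropies of invariant measures. Section~\ref{sec:min} uses the approximation by conjugation method \cite{AK,FH}. Its base map has the type of non-unique ergodicity found in \cite{F,Win}. Minimal skew products with hyperbolic fibres go back to Herman \cite{H}, whose setting we use for Theorem~\ref{thm:an}.

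\medskip
\noindent\textbf{Outline of paper.} Section~\ref{sec:bg} collects background and reduces bounded functions to finitely valued ones. Section~\ref{sec:tape} constructs the flow that carries the tape, and Section~\ref{sec:min} builds minimal diffeomorphisms from it. Section~\ref{sec:steer} proves Theorems~\ref{thm:se}--\ref{thm:main}. Section~\ref{sec:an}, which is independent of the rest, proves Theorem~\ref{thm:an}. Section~\ref{sec:q} lists open questions.

\section{Background}\label{sec:bg}

\subsection{Sets of integers and classes of systems}

We write $\T=\R/\Z$ and $\N_0=\N\cup\{0\}$. The upper Banach density of $S$ is $d^*(S)=\lim_{L}\max_m|S\cap[m,m+L)|/L$. A set $S$ is not piecewise syndetic exactly when, for every $L$, all sufficiently long intervals contain $L$ consecutive integers outside $S$. A system is \emph{strictly ergodic} if it is minimal and uniquely ergodic, and \emph{totally minimal} if all its positive powers are minimal. Invariant measures are always probability measures.

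We use the following known results.
\begin{enumerate}[label=(F\arabic*)]
\item If $S$ is an interpolation set for systems of finite entropy, or a weak interpolation set of all orders for uniquely ergodic systems, then $d^*(S)=0$. If $S$ is a weak interpolation set of order $2$ for minimal systems, then it is not piecewise syndetic. See \cite[Proposition 1.6, Theorems 1.5 and 1.9]{KLMPR} and \cite{GW}.
\item Topological entropy is upper semicontinuous on the $C^\infty$ self-maps of a compact manifold \cite{Y,N}.
\item If a flow on a compact metric space is minimal (respectively uniquely ergodic), then so is its time-$\rho$ map for all but countably many $\rho$. Indeed, an exceptional $\rho\neq0$ gives a continuous (respectively measurable) eigenfunction whose frequency is a nonzero multiple of $1/\rho$.
\end{enumerate}

\subsection{From finitely many values to bounded functions}

The next lemma stores infinitely many digits for each point of $S$ on a slightly larger set.

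\begin{Lemma}\label{lem:code}
Suppose $d^*(S)=0$. There are $S'\supset S$ with $d^*(S')=0$ and integers $r_1,r_2,\dots$ with the following property. For any functions $f_j\colon S\to\{0,1\}$, $j\in\N$, there is $g\colon S'\to\{1,\dots,32\}$ such that $f_j(n)=f_j(n')$ whenever $n,n'\in S$ satisfy
\[
g(n+i)=g(n'+i)\quad\text{for all }|i|\le r_j\text{ with }n+i,\,n'+i\in S'.
\]
\end{Lemma}

\begin{proof}
We view a value of $g$ as five bits, arranged in three tracks. Call a dyadic interval $J=[m2^k,(m+1)2^k)$ \emph{occupied} if it meets $S$.

On the first track, write $n\bmod2$ at each $n\in S$. On the second, write three bits at the midpoint of each occupied $J$ with $k\ge1$: the parity of $m$, and which halves of $J$ are occupied. Distinct intervals have distinct midpoints.

For each $j$ choose $k_j>j$ such that every dyadic interval $J$ of length $r_j=2^{k_j}$ contains at most $2^{k_j-j}$ points of $S$. On the third track, write the value of $f_j$ at the $i$-th point of $S\cap J$ on the $i$-th integer of $J$ that is congruent to $2^{j-1}$ modulo $2^j$. These residue classes are disjoint for different $j$.

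Let $S'$ be the set of positions used, and set the remaining bits to $0$. For each $l$, the points of $S'$ not divisible by $2^l$ lie within a bounded distance of $S$. Hence $d^*(S')\le2^{-l}$ for all $l$.

Let $n,n'$ be as in the statement. The first track gives $n\equiv n'\pmod2$. Suppose $n\equiv n'\pmod{2^k}$ with $k<k_j$. The dyadic intervals of length $2^k$ containing $n$ and $n'$ are occupied and differ by the translation $n'-n$. Their midpoints then give $n\equiv n'\pmod{2^{k+1}}$. So the dyadic intervals $J\ni n$ and $J'\ni n'$ of length $r_j$ differ by $n'-n$. Descending through their occupied halves gives $S\cap J'=(S\cap J)+n'-n$. Thus $n$ and $n'$ have the same rank in their intervals, and the third track gives $f_j(n)=f_j(n')$.
\end{proof}

\section{A reversible flow carrying a subshift}\label{sec:tape}

Let $\mathcal A$ be a finite alphabet with a distinguished \emph{blank} letter. Let $Y\subset\mathcal A^\Z$ be a subshift, with left shift $\sigma$, that contains the blank sequence and is invariant under reversal. We call the points of $Y$ \emph{tapes} and their coordinates \emph{cells}. We say that $Y$ is \emph{sparse} if the nonblank letters of every tape have density zero.

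\begin{Proposition}\label{prop:tape}
There are a closed connected $4$-manifold $M$ and a smooth involution $w$ of $M$, both independent of $\mathcal A$ and $Y$, a smooth flow $\varphi^t$ on $M$, and a continuous map $\xi\mapsto y_\xi$ from $Y$ to $M$, such that:
\begin{enumerate}
\item $w\varphi^t=\varphi^{-t}w$.
\item $\varphi^ty_\xi=\varphi^{t'}y_{\xi'}$ if and only if $t-t'\in2\Z$ and $\xi'=\sigma^{t-t'}\xi$.
\item There is $C$ such that $\operatorname{dist}(\varphi^ty_\xi,\varphi^ty_{\xi'})\le C2^{-|t-m|}$ whenever $\xi,\xi'$ differ only in cell $m$.
\item Given $\sgn\colon\mathcal A\to\{-1,0,1\}$ and a smooth $\beta\colon\R\to[0,1]$ supported in $(0,1)$, there is a smooth $\chi\colon M\to[-1,1]$ with $\chi(\varphi^ty_\xi)=\sgn(\xi_m)\beta(t-m)$ for $t\in[m,m+1]$.
\item Every $\varphi$-invariant measure is carried by $\{\varphi^ty_\xi:t\in\R,\ \xi\in Y\}$.
\end{enumerate}
\end{Proposition}

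\begin{proof}
\emph{A symmetric horseshoe.} Number the letters $0,\dots,|\mathcal A|-1$, with $0$ the blank, and put $N=10|\mathcal A|$. Embed $\mathcal A^\Z$ in $[0,1/10]^2$ by
\[
\iota(\xi)=\Bigl(\sum_{n\ge1}\xi_{-n}N^{-n},\ \sum_{n\ge1}\xi_{n-1}N^{-n}\Bigr).
\]
The sets $\iota\{\xi_0=a\}$ lie in disjoint horizontal strips. Hence there is a vector field $V_x$ on $\R^2$, depending smoothly on a time $x\in[0,1/2]$, whose flow $e$ from time $0$ to time $1/2$ equals $(z_1,z_2)\mapsto((z_1+a)/N,z_2)$ on $\iota\{\xi_0=a\}$. We take it supported in $|z|<1/2$ and zero for $x$ near $0$ and $1/2$.

Let $j$ exchange the two coordinates. Extend $V_x$ to be $1$-periodic in $x$, with $V_{-x}=-j_*V_x$. Its flow from time $0$ to time $1$ is $je^{-1}je$. If $\xi'_n=\xi_{-n}$, then $je\iota(\xi)=e\iota(\xi')$ and $j\iota(\xi')=\iota(\sigma\xi)$. So this flow sends $\iota(\xi)$ to $\iota(\sigma\xi)$.

Write $S^3=\{(\zeta,z)\in\C\times\R^2:|\zeta|^2+|z|^2=1\}$. For $|z|<1$, put $\zeta=\sqrt{1-|z|^2}\,\exp(\pi ix)$ with $x\in\R/2\Z$. Let $\chi_0(z)$ be a radial cutoff, equal to $1$ for $|z|\le1/2$ and to $0$ near $|z|=1$. The vector field $V=\chi_0\partial_x+V_x$ on $S^3$ is reversed by the commuting involutions
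\[
r(\zeta,z)=(\bar\zeta,jz),\qquad r'(\zeta,z)=(-\bar\zeta,jz).
\]
Let $y_\xi$ be the point with $x=0$ and $z=\iota(\xi)$. Let $\Lambda$ be the union of the $V$-orbits of the points $y_\xi$, $\xi\in Y$. This set is compact and invariant under $r$ and $r'$. It contains both critical points $(\pm1,0)$ of $\operatorname{Re}\zeta$, because they lie on the orbit of the blank tape.

\emph{A plug.} Choose a smooth $\psi\ge0$ on $S^3$, invariant under $r$ and $r'$, with zero set $\Lambda$. On $S^3\times\R$ consider
\[
\widehat V=\cos(\pi s)\,V+\bigl(\psi(y)+\sin^2(\pi s)\bigr)\partial_s .
\]
This field is preserved by $\gamma(y,s)=(ry,s+1)$ and reversed by $w(y,s)=(r'y,-s)$. Since $w\gamma w=\gamma^{-1}$, both $\widehat V$ and $w$ descend to $M=(S^3\times\R)/\langle\gamma\rangle$.

For each $n\in\Z$, the reflection $(y,s)\mapsto(y,2n+1-s)$ also reverses $\widehat V$. If $y\notin\Lambda$, the orbit of $(y,n)$ reaches the level $s=n+\frac12$ in finite time. By the reflection it then reaches $(y,n+1)$. The same holds backwards in time.

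Consequently the union $O$ of the orbits through $(S^3\setminus\Lambda)\times\{0\}$ is open, and the flow identifies it with $(S^3\setminus\Lambda)\times\R$. It contains $(S^3\setminus\Lambda)\times\Z$ and is invariant under $\gamma$ and $w$. Define $U\colon O\to\R$ to be $\operatorname{Re}\zeta(y)$ on the orbit of $(y,0)$. Then $U$ is a smooth first integral without critical points, $U\circ\gamma=U$, and $U\circ w=-U$. From now on we regard $O$ as a subset of $M$.

\emph{Removing unwanted measures.} Fix a $w$-invariant metric on $M$. Choose a smooth $w$-invariant function $h>0$ on $O$ such that $h\nabla U$, extended by zero, is smooth on $M$. A countable sum of bump functions with rapidly decreasing coefficients will do. Let $\varphi$ be the flow of $\widehat V+h\nabla U$. It is reversed by $w$, and it agrees with the flow of $\widehat V$ on the invariant set $M\setminus O$.

The function $U$ strictly increases along $\varphi$-orbits in $O$. An orbit outside $O\cup(\Lambda\times\{0\})$ stays between two consecutive integer levels, and $s$ strictly increases along it. So every recurrent point lies in $\Lambda\times\{0\}$, and Poincar\'e recurrence gives (5).

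Identify $\Lambda$ with $\Lambda\times\{0\}$, where $\varphi$ is the flow of $V$. Then (2) and (3) follow from the formula for $\iota$. For (4), note that the compact sets
\[
\{\varphi^ty_\xi:\ m\in\{0,1\},\ \xi_m=a,\ t-m\in\operatorname{supp}\beta\},\qquad a\in\mathcal A,
\]
are disjoint. Take a smooth function $M\to[-1,1]$ equal to $\sgn(a)$ on the set indexed by $a$. Multiply it by a smooth function $M\to[0,1]$ that equals $\beta(x\bmod1)$ on $\Lambda$.
\end{proof}

Suppose $Y$ is sparse. Then the only $\varphi$-invariant measure is the measure $\nu_0$ on the periodic orbit of the blank tape, which has period $2$. In particular $w_*\nu_0=\nu_0$, and $\varphi$ has zero entropy. Moreover, $\varphi^t$ is uniquely ergodic for irrational $t$. Indeed, a $\varphi^t$-invariant measure averages to $\nu_0$ along the flow, so it is carried by that periodic orbit.

\section{Minimal diffeomorphisms with rare interruptions}\label{sec:min}

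Let $Z=\T^2\times M$, with points $(x,y)=(\theta,b,y)$. The involution
\[
\Sigma(\theta,b,y)=(\theta,b+\tfrac12,wy)
\]
has no fixed points. Put $Q=Z/\Sigma$ and $X=Q\times\T$. If $F$ commutes with $\Sigma$, we write $\bar F$ for the induced map of $Q$. Fix
\[
I=[0.23,0.27],\qquad I_0=[-0.02,0.02],\qquad x_0=(0,\tfrac14).
\]

The next proposition gives a minimal map that follows $\varphi$ exactly, except during windows. The essential point is that the spacing of the windows can be chosen after their length.

\begin{Proposition}\label{prop:machine}
There are a minimal $C^\infty$ diffeomorphism $F$ of $Z$ commuting with $\Sigma$, with $\bar F$ isotopic to the identity, points $x_n\in\T^2$, real numbers $P_n$ with $P_0=0$, sets $B_k\subset\N$, and positive integers $\ell_k,C_k,W_k$, such that:
\begin{enumerate}
\item $B_k$ is a union of intervals, called windows of level $k$, each with at most $\ell_k$ elements. Their mutual distances are at least $W_k$, and $\min B_k\ge W_k\ge k$.
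\item $|P_{n+1}-P_n|\le1/2$ for all $n\ge0$. If $n\notin\bigcup_kB_k$, then $P_{n+1}-P_n\ge1/4$, $x_n\in\T\times I$, and $F^n(x_0,y)=(x_n,\varphi^{P_n}y)$ for all $y$.
\item If $k$ is the largest index with $n\in B_k$, there is a $C_k$-Lipschitz map $\Pi\colon M\to M$ with $F^n(x_0,y)=(x_n,\Pi\varphi^{P_n}y)$ for all $y$.
\item If $Y$ is sparse, then $\bar F$ is uniquely ergodic and has zero entropy.
\end{enumerate}
Furthermore, $W_k$ can be required to exceed any prescribed function of $k,\ell_k,C_k,W_1,\dots,W_{k-1}$.
\end{Proposition}

The rest of this section is the proof.

\subsection{Models and inductive data}

Call $\omega\in C^\infty(\T)$ \emph{admissible} if $\omega(b+\frac12)=-\omega(b)$, $\omega=0$ on $I_0$, and $\omega$ is a positive irrational constant $\lambda$ on $I$. The \emph{models} are the maps
\[
G_{\alpha,\omega}(\theta,b,y)=(\theta+\alpha,b,\varphi^{\omega(b)}y).
\]
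Let $\mathcal L$ be the group of maps $(x,y)\mapsto(\Theta x,\varphi^{a(x)}y)$, where $\Theta$ is a diffeomorphism of $\T^2$ commuting with $b\mapsto b+\frac12$, and the smooth function $a$ changes sign under this translation. We give $\mathcal L$ the $C^\infty$ topology on the pairs $(\Theta,a)$, and call $\Theta$ the base map. Elements of $\mathcal L$ commute with $\Sigma$.

Stage $k$ starts with the following data:
\begin{itemize}
\item an element $L_k\in\mathcal L$ whose base map $H_k$ fixes $x_0$;
\item a diffeomorphism $\Pi_{k-1}$ of $Z$ that commutes with $\Sigma$ and preserves each fibre $\{x\}\times M$;
\item an admissible $\omega_k$, and a rational $\alpha_k=p/q$ in lowest terms.
\end{itemize}
We set
\[
E_k=L_kG_{\alpha_k,\omega_k}L_k^{-1},\qquad F_k=\Pi_{k-1}E_k\Pi_{k-1}^{-1},\qquad (\theta_k,b_k)=H_k^{-1},\qquad r_k=q\theta_k .
\]
Thus $\theta_k,b_k,r_k$ are functions from $\T^2$ to $\T$. Initially $L_1=\Pi_0=\id$, and $|\omega_1|\le\lambda_1$ with $0.3<\lambda_1<0.4$.

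Fix a countable base $(O_i)$ of nonempty open subsets of $Z$. Fix also a sequence $(f_i)$ that is dense among the continuous $\Sigma$-invariant functions. The number $\alpha_k$ is the last of the data to be chosen, and $q$ is taken so large that:
\begin{enumerate}[label=(\alph*)]
\item $H_k$ maps horizontal segments of length $1/q$ to sets of diameter less than $1/k$.
\item If $i\le k$ and $O_i$ meets $H_k(\T\times\{0\})\times M$, then $(\Pi_{k-1}L_k)^{-1}O_i$ contains a nonempty open box $U_i\times U_i'\times U_i''$, where $U_i$ is an arc longer than $2/q$ and $0\in U_i'$.
\end{enumerate}

Each perturbation below can be made arbitrarily small. We choose them so that $E_k$ converges in $\mathcal L$ and $F_k$ converges in the group of $C^\infty$ diffeomorphisms. Whenever we obtain an open property, we keep all later maps in a closed neighborhood where it holds, so that the limits have it too. In particular, we require:
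\begin{enumerate}[label=(\alph*),start=3]
\item The function $a$ of every $E_j$, and of the limit, is uniformly within $1/20$ of $\omega_1$.
\item The base map $\Theta$ of every $E_j$ with $j\ge k$, and of the limit, satisfies $b_k(\Theta^nx_0)\in I$ for $0\le n\le k$.
\item If $Y$ is sparse, the limit of the $F_j$ has entropy less than $1/k$.
\end{enumerate}
Condition (d) is possible because the base map of $E_k$ preserves $b_k$, and $b_k(x_0)=1/4$. For (e), observe that $G_{\alpha_k,\omega_k}^q$ acts on each fibre by a time map of $\varphi$. So $F_k$ has zero entropy, and (F2) applies.

\subsection{The inductive step}

Write $\omega=\omega_k$ and $G=G_{\alpha_k,\omega_k}$.

\medskip\noindent\emph{Step 1: a conjugacy where $\omega$ vanishes.}
Since $M$ is compact and connected, there are diffeomorphisms $A_1,\dots,A_m$ of $M$, isotopic to the identity, such that $\bigcup_lA_l^{-1}U_i''=M$ for each box in (b). Choose an arc $J\subset I_0\cap\bigcap_iU_i'$. Choose a smooth family of diffeomorphisms $A(b)$ that equals $A_l$ on a subarc $J_l\subset J$, satisfies $A(b+\frac12)=wA(b)w$, and is the identity outside $J\cup(J+\frac12)$.

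The map $\kappa(\theta,b,y)=(\theta,b,A(b)y)$ commutes with $\Sigma$ and with $G$. Put
\[
\Pi_k=\Pi_{k-1}L_k\kappa L_k^{-1}.
\]
Then $F_k=\Pi_kE_k\Pi_k^{-1}$, and
\begin{equation}\label{eq:supp}
\Pi_k=\Pi_{k-1}\quad\text{on the fibre over $x$ whenever }b_k(x)\notin I_0\cup(I_0+\tfrac12).
\end{equation}
Let $C_k$ bound the Lipschitz constants of $\Pi_k$ on the fibres.

\medskip\noindent\emph{Step 2: a slow motion of the base.}
Fix an even smooth function $v\colon\T\to[0,1]$ with zero set $\pm[0.06,0.08]$, equal to $1$ outside $\pm[0.05,0.09]$. Let $\delta_0\le0.01$ be small and positive, and let $I'\subset I$ be a short arc around $1/4$. Both are specified in Step 4, in terms of the functions $f_i\circ\Pi_kL_k$ only. Choose an orientation-preserving diffeomorphism $c$ of $\T$ that commutes with $b\mapsto b+\frac12$, fixes $1/4$, and maps $[\delta_0,\frac12-\delta_0]$ into $I'$. Put
\[
h(\theta,b)=(\theta,c(b+q\theta)).
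\]

For $0<\eps<10^{-3}$ and $0\le\delta\le1$, let $\vartheta$ be the time-one map of
\begin{equation}\label{eq:slow}
\dot\theta=\frac{\eps}{q}\bigl(v(q\theta)+\delta\bigr),
\end{equation}
composed with the rotation by $p/q$. Define
\[
G'(\theta,b,y)=\bigl(h(\vartheta\times\id)h^{-1}(\theta,b),\ \varphi^{\omega(b)}y\bigr).
\]
The map $h$ commutes with the rotation by $p/q$. Hence $G'\to G$ in $\mathcal L$ as $\eps\to0$, \emph{uniformly in $\delta$}. Put $E'=L_kG'L_k^{-1}$ and $F'=\Pi_kE'\Pi_k^{-1}$.

Along an orbit of $G'$ we have $b=c(b'+r)$, where $b'$ is constant and $r=q\theta$ evolves by the time-one map of $\dot r=\eps(v(r)+\delta)$.

\medskip\noindent\emph{Step 3: choosing $\eps$.}
If $\delta>0$, the coordinate $b$ winds monotonically around $\T$ in steps of size $O(\eps)$. While it crosses $I_0$, the coordinate $y$ does not change. Take $\eps<1/(4q)$ so small that every crossing spends at least $q$ consecutive steps in each $J_l$. During these steps $\theta$ stays within $2\eps$ of an orbit of the rotation by $p/q$, so it visits each $U_i$.

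Choosing $l$ with $A_ly\in U_i''$, we see that the image under $\kappa$ of every forward $G'$-orbit meets every box in (b). Since $\Pi_kL_k=\Pi_{k-1}L_k\kappa$, every forward $F'$-orbit meets every $O_i$ considered in (b). By compactness this property is open.

Fix such an $\eps$, small enough also for all earlier requirements, and set $\ell_k=\lceil2/\eps\rceil$. Now prescribe $W_k$, as large as desired.

\medskip\noindent\emph{Step 4: choosing $\delta$.}
The increments of $r_k$ under the base map of $E'$ are positive. We require the increments under all later base maps $\Theta$, and under the limit, to agree with them within a factor of $2$. The increments under $\Theta$ are then positive and at most $4\eps$. They are at least $\eps/2$ when $r_k\notin[-0.1,0.1]$, and at most $2\eps\delta$ when $r_k\in[0.06,0.07]$. Also $r_k(x_0)=0$. Therefore, for small $\delta$, the set
\begin{equation}\label{eq:B}
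\{n\ge0:\ r_k(\Theta^nx_0)\notin[-0.1,0.1]\}
\end{equation}
has the form required of $B_k$ in (1).

For $\delta>0$, the flow \eqref{eq:slow} is conjugate to a linear flow and contains the rotation by $1/q$. Hence $\vartheta$ is conjugate to a rotation by some $\alpha'$, through a diffeomorphism $e$ with $e(0)=0$. The period of the flow is continuous and strictly monotone in $\delta$, so we may restrict to values of $\delta$ for which $\alpha'$ is irrational. The invariant measure $m_\delta$ of $\vartheta$ has density proportional to $1/(v(q\theta)+\delta)$. As $\delta\to0$, it converges to normalized Lebesgue measure $m_0$ on $\{v(q\theta)=0\}$.

Suppose $Y$ is sparse. Put $\tilde f_i=f_i\circ\Pi_kL_k$ for $i\le k$. These functions are $\Sigma$-invariant. In Step 2 we choose $I'$ so that $\tilde f_i(\theta,b,y)$ is within $1/k$ of $\tilde f_i(\theta,\frac14,y)$ for $b\in I'$. We choose $\delta_0$ so that $100\delta_0\|\tilde f_i\|_\infty<1/k$.

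Let $\nu$ be a limit of ergodic $G'$-invariant measures as $\delta\to0$. Its projection to $\T^2$ is the image of $m_0$ under $\theta\mapsto(\theta,c(b'+q\theta))$ for some $b'$. It is invariant under the map $G'$ with $\delta=0$, and this map agrees with $G$ on its support. So $\nu$ is $G^q$-invariant.

Outside a set of $m_0$-measure at most $100\delta_0$, we have $c(b'+q\theta)\in I'\cup(I'+\frac12)$. Over such points $G^q$ acts by $\varphi^{\pm q\lambda}$, so almost every conditional measure of $\nu$ there equals $\nu_0$. Using $\Sigma$-invariance and $w_*\nu_0=\nu_0$, we get
\[
\Bigl|\int\tilde f_i\,d\nu-\iint\tilde f_i(\theta,\tfrac14,y)\,d\nu_0(y)\,dm_0(\theta)\Bigr|\le\frac3k .
\]
The double integral does not depend on $\nu$. Thus for small $\delta$ the integrals of $f_i$ against any two $F'$-invariant measures differ by less than $8/k$, for every $i\le k$. This property is open as well. Fix $\delta$.

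\medskip\noindent\emph{Step 5: returning to a model.}
Let $\hat h\in\mathcal L$ act by $h\circ(e\times\id)$ on the base and trivially on $M$. Then
\[
\hat h^{-1}G'\hat h(\theta,b,y)=(\theta+\alpha',b,\varphi^{\tilde a(\theta,b)}y),\qquad \tilde a(\theta,b)=\omega\bigl(c(b+qe(\theta))\bigr).
\]
The mean of $\tilde a$ in $\theta$ is
\[
\omega'(b)=\text{const}\cdot\int_\T\frac{\omega(c(b+r))}{v(r)+\delta}\,dr .
\]
The weight $1/(v+\delta)$ is a constant plus a nonzero, nonnegative, even function supported in $\pm[0.05,0.09]$. The constant contributes nothing, because $\omega\circ c$ changes sign under translation by $1/2$. For $b\in I_0$, we have $\omega(c(b+r))=\pm\lambda$ when $r\in\pm[0.05,0.09]$, so $\omega'(b)=0$. For $b\in I$, we have $\omega(c(b+r))=\lambda$ on both intervals, so $\omega'$ is a positive constant on $I$. Hence there are admissible functions $\omega_{k+1}$, scalar multiples of $\omega'$, arbitrarily close to $\omega'$.

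Approximate $\tilde a$ in $C^\infty$ by a partial Fourier sum in $\theta$. As $\alpha'$ is irrational, this sum equals $\omega'(b)+\eta(\theta+\alpha',b)-\eta(\theta,b)$ for a smooth $\eta$ that changes sign under $b\mapsto b+\frac12$. Put $\hat\eta(x,y)=(x,\varphi^{\eta(x)}y)$ and $L_{k+1}=L_k\hat h\hat\eta$. Then $L_{k+1}G_{\alpha',\omega'}L_{k+1}^{-1}$ is as close to $E'$ as we wish.

Finally, choose $\omega_{k+1}$ close to $\omega'$, and a rational $\alpha_{k+1}$ close to $\alpha'$ with large denominator. Then $E_{k+1}$ and $F_{k+1}$ are as close to $E'$ and $F'$ as required. The new base map $H_{k+1}=H_kh(e\times\id)$ fixes $x_0$, and
\begin{equation}\label{eq:b}
b_k=c(b_{k+1}+r_k).
\end{equation}
This completes the inductive step.

\subsection{The limit}

Let $F=\lim F_k$ and $E=\lim E_k$, with $E(x,y)=(\Theta x,\varphi^{a(x)}y)$. Each $\bar F_k$ is isotopic to the identity, and hence so is $\bar F$.

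The curve $\theta\mapsto(\theta,c(q\theta))$ meets every horizontal segment of length $1/q$. By (a), the curve $H_{k+1}(\T\times\{0\})$ is $1/k$-dense. So every $O_i$ is eventually considered in (b), and $F$ is minimal by Step 3. Step 4 and (e) give (4), since $\bar F$-invariant measures lift to $F$-invariant measures.

Set $x_n=\Theta^nx_0$ and $P_n=\sum_{i<n}a(x_i)$, and define $B_k$ by \eqref{eq:B}. Then (1) holds. Fix $n$. Let $k$ be the largest index with $n\in B_k$, or $k=0$ if there is none. We claim that
\[
b_i(x_n)\in I\qquad\text{for all }i>k.
\]
For $i\ge n$ this is (d). If $b_{i+1}(x_n)\in I$ and $n\notin B_i$, then $b_{i+1}(x_n)+r_i(x_n)\in[0.13,0.37]$, so $b_i(x_n)\in I$ by \eqref{eq:b}. The claim follows by descending induction.

Let $\Theta_j$ be the base map of $E_j$. For large $j$ we have $b_i(\Theta_j^nx_0)\notin I_0\cup(I_0+\frac12)$ for all $k<i\le j$. This follows from (d) when $i\ge n$, and from the claim and continuity for the finitely many other $i$. By \eqref{eq:supp}, $\Pi_j=\Pi_k$ on the fibre over $\Theta_j^nx_0$, while $\Pi_j$ is the identity on the fibre over $x_0$. Hence $F_j^n(x_0,y)=\Pi_kE_j^n(x_0,y)$. Letting $j\to\infty$ gives
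\[
F^n(x_0,y)=\Pi_k(x_n,\varphi^{P_n}y).
\]
This proves (3). When $k=0$, the claim with $i=1$ gives $x_n\in\T\times I$, and (c) gives the rest of (2). \qed

\section{Steering the windows into the gaps}\label{sec:steer}

We now prove Theorem~\ref{thm:main}. Adding the powers of $2$ to $S$, we may assume that $S$ is infinite.

\subsection{Choice of the system}

The alphabet consists of the blank, two \emph{steering letters} $+$ and $-$, and the \emph{data letters} $1,\dots,K$. Put $\sgn(\pm)=\pm1$, and let $\sgn$ vanish on the other letters. If $d^*(S)>0$, let $Y$ be the full shift.

Suppose $d^*(S)=0$. Let $u_0$ be the least concave majorant on $[0,\infty)$ of $L\mapsto\max_t|S\cap[t,t+L]|$. Then $1\le u_0(L)\le L+1$ and $u_0(L)=o(L)$. Put
\[
u(L)=\sqrt{L\,u_0(L)}.
\]
Both $u_0$ and $u$ are nondecreasing. The ratios $u_0(L)/L$, $u(L)/L$ and $u_0(L)/u(L)$ are nonincreasing and tend to $0$. Let $Y$ consist of the tapes with at most $10^7u(L)$ nonblank letters in any $L$ consecutive cells, for all $L\in\N$. This subshift is sparse.

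Apply Proposition~\ref{prop:tape}, with $\beta=1$ on $[1/4,3/4]$. Since $I$ and $I+\frac12$ are disjoint, there is a smooth $\Sigma$-invariant function $\tau\colon Z\to[0.9,1.1]$ with
\[
\tau(\theta,b,y)=1+\tfrac1{10}\chi(y)\qquad\text{for }b\in I.
\]
Now apply Proposition~\ref{prop:machine}. Given $\ell_k$, $C_k$ and $W_1,\dots,W_{k-1}$, choose integers $R_k,R_k',W_k$, in this order, so that
\begin{equation}\label{eq:R}
\begin{gathered}
R_k\ge300\cdot2^k\ell_k,\qquad 2C\,C_k\operatorname{Lip}(\tau)\,2^{-R_k/10}\le10^{-3},\\
R_k'=3000\cdot2^kR_k+W_1+\dots+W_{k-1},\qquad W_k\ge100R_k'.
\end{gathered}
\end{equation}
One more lower bound on $W_k$, depending only on $k$, $R_k'$ and $S$, is imposed in the proof of Lemma~\ref{lem:schedule}.

Let $\Psi$ be the special flow over $\bar F$ with roof $\tau$. It is a smooth minimal flow on the mapping torus of $\bar F$, which is diffeomorphic to $X$. If $d^*(S)=0$, it is uniquely ergodic, and it has zero entropy by Abramov's formula. By (F3) there is $\rho\in[10^7,2\cdot10^7]$ such that
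\[
T=\Psi^\rho
\]
is totally minimal, and uniquely ergodic when $d^*(S)=0$. It remains to prove the interpolation property. Write $\rho S=\{s_1<s_2<\cdots\}$ and $s_0=0$.

For $\xi\in Y$ put
\[
z_n(\xi)=F^n(x_0,y_\xi),\qquad \tau_n(\xi)=\tau(z_n(\xi)),\qquad t_\xi(n)=\sum_{i<n}\tau_i(\xi).
\]
Denoting images in $Q$ by a bar, we have $\Psi^{t_\xi(n)}\bar z_0(\xi)=\bar z_n(\xi)$. We call $n\in\N_0$ a \emph{step} and $\lfloor P_n\rfloor$ its cell.

\subsection{The effect of one letter}

A step is \emph{good} if it lies in no $B_k$. It is \emph{safe} if its distance from $B_k$ is at least $R_k$ for all $k$, and \emph{very safe} if this distance is at least $R_k'$ for all $k$. The step $0$ is very safe.

\begin{Lemma}\label{lem:safe}
\leavevmode
\begin{enumerate}
\item If $n$ is safe and $i\ne n$, then $(P_i-P_n)/(i-n)\ge1/5$.
\item In an interval containing a very safe step, at least $99\%$ of the steps are safe.
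\item Let $n\ge10$ be safe. Suppose $\xi'\in Y$ is obtained from $\xi\in Y$ by replacing a blank in the cell of $n$ by a letter $a$. Then
\[
|\tau_i(\xi')-\tau_i(\xi)|\le2^{-|i-n|/10}\qquad\text{for all }i\ge0.
\]
If $a$ is a steering letter and $N\ge n+5$, then $\frac1{20}\le\sgn(a)\bigl(t_{\xi'}(N)-t_\xi(N)\bigr)\le\frac12$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $J$ be an interval containing a safe step. It meets $B_k$ only if $|J|\ge R_k$, and then it meets at most $|J|/W_k+2\le3|J|/R_k$ windows of level $k$. By \eqref{eq:R}, $|J\cap B_k|\le2^{-k}|J|/100$. So at most $|i-n|/50$ of the steps between $i$ and $n$ fail to be good. Proposition~\ref{prop:machine}(2) now gives (1).

Similarly, an interval $J$ containing a very safe step meets the $R_k$-neighborhood of $B_k$ only if $|J|\ge R_k'/2$. It then meets at most $5|J|/R_k'$ components of this neighborhood, each with at most $3R_k$ elements. Summing over $k$ gives (2).

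For (3), let $m=\lfloor P_n\rfloor$. At a good step $i$, the change in $\tau_i$ is $\frac1{10}\sgn(a)\beta(P_i-m)$. By (1) this vanishes unless $|i-n|<5$. The steps within distance $5$ of $n$ are good, and there $P$ has increments in $[1/4,1/2]$. Hence $1\le\sum_i\beta(P_i-m)\le4$.

Now suppose $i$ is not good, and let $k$ be the largest index with $i\in B_k$. Then $|i-n|\ge R_k$ and $|P_i-m|\ge|i-n|/5-1$. By Propositions~\ref{prop:tape}(3) and~\ref{prop:machine}(3), the change in $\tau_i$ is at most
\[
2C\,C_k\operatorname{Lip}(\tau)\,2^{-|i-n|/5}\le10^{-3}\,2^{-|i-n|/10}.
\]
These errors sum to less than $0.03$. Both assertions follow.
\end{proof}

\subsection{A schedule}

Let $t(n)$ denote $t_\xi(n)$ for the blank tape. We first decide how far each step should be moved in time.

\begin{Lemma}\label{lem:schedule}
There is $D\colon\N_0\to\R$ with $D(0)=0$ and $|D(n+1)-D(n)|\le10^{-4}$, such that
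\[
\operatorname{dist}\bigl(t(n)+D(n),\ \rho S\bigr)\ge2\qquad\text{whenever $n$ is not very safe.}
\]
If $d^*(S)=0$, the total variation of $D$ on any interval of length $L\ge1$ is at most $u(L)$.
\end{Lemma}

\begin{proof}
The conditions are closed under pointwise limits. So it suffices to deal with the windows of levels at most $k_0$, for arbitrary $k_0$. We take $D=\sum_{k\le k_0}D^{(k)}$ and construct the summands from the top level down.

For a window $J$ of level $k$, let $J^+$ be its $R_k'$-neighborhood. The function $D^{(k)}$ equals a constant $h_J\ge0$ on $J^+$. It decreases linearly to $0$ over a distance $W_k/4$ on each side of $J^+$, and vanishes elsewhere. These trapezoids have disjoint supports, which avoid $0$. We will ensure that
\begin{equation}\label{eq:h}
h_J\le2^{-k}10^{-4}\,W_k/4 .
\end{equation}
This gives the bound on the increments of $D$.

Suppose the higher levels have been treated, and put $t^{(k)}=t+\sum_{j>k}D^{(j)}$. Its increments lie in $[1/2,2]$, so $t^{(k)}(J^+)$ spans an interval of length at most $6R_k'$. We choose $h_J$ so that this interval, translated by $h_J$, is at distance at least $R_k'$ from $\rho S$. The lower levels will move it by at most $W_1+\dots+W_{k-1}\le R_k'-2$, so the distance condition will hold.

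Since $S$ is not piecewise syndetic, intervals of length $8R_k'$ missing $\rho S$ occur with bounded gaps, uniformly for $\rho\in[10^7,2\cdot10^7]$. So $h_J$ can be bounded in terms of $S$ and $R_k'$, and \eqref{eq:h} holds once $W_k$ is large. This finishes the proof when $d^*(S)>0$.

Suppose $d^*(S)=0$. We require instead that
\begin{equation}\label{eq:W}
10^8\,2^kR_k'\,u_0(W_k)\le u(W_k)\le W_k .
\end{equation}
Let $N_J\le2u_0(W_k)$ be the number of points of $\rho S$ within distance $W_k$ of $t^{(k)}(\min J)$. Only these points can exclude a value $h_J\in[0,W_k/2]$, and each excludes an open interval of length at most $8R_k'$. So we can take $h_J\le8R_k'N_J$, which implies \eqref{eq:h}.

On an interval of length $L\le W_k$, the variation of $D^{(k)}$ is at most
\[
64R_k'\,L\,\frac{u_0(W_k)}{W_k}\le2^{-k}L\,\frac{u(W_k)}{W_k}\le2^{-k}u(L).
\]
Now take an interval of length $L\ge W_k$, and consider the windows whose trapezoids meet it. The points counted by their numbers $N_J$ lie in an interval of length $8L$, and each is counted at most five times. So the variation of $D^{(k)}$ is at most
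\[
2\cdot8R_k'\cdot5u_0(8L)\le640R_k'u_0(L)\le2^{-k}u(L),
\]
by \eqref{eq:W} and the monotonicity of $u_0/u$. Summing over $k$ completes the proof.
\end{proof}

\subsection{Writing the tape}

The increments of $t+D$ lie in $[0.8,1.2]$. Put $n_0=0$, and for $j\ge1$ choose $n_j$ with $|t(n_j)+D(n_j)-s_j|\le1$. Each $n_j$ is very safe by Lemma~\ref{lem:schedule}. Set
\[
g_j=n_j-n_{j-1}\ge10^6,\qquad \Delta_j=|D(n_j)-D(n_{j-1})|\le10^{-4}g_j,\qquad N_j=\lceil20(\Delta_j+300)\rceil .
\]
Then $g_j/(4N_j)\ge10$. By Lemma~\ref{lem:safe}(2), the interval $[n_{j-1}+10,n_j-10]$ contains at least $g_j/2$ safe steps. Going from left to right, select $N_j$ of them at mutual distances at least $g_j/(4N_j)$. Call these the \emph{slots} of the $j$-th gap. The slots and the steps $n_j$, $j\ge1$, are the \emph{writing steps}. Their cells are distinct by Lemma~\ref{lem:safe}(1).

\begin{Lemma}\label{lem:inY}
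Every sequence in $\mathcal A^\Z$ that is blank outside the cells of the writing steps belongs to $Y$.
\end{Lemma}

\begin{proof}
We may assume $d^*(S)=0$. Let $J$ be an interval of steps of length $L\ge1$. It contains at most $u_0(4L)\le8u(L)$ of the steps $n_j$, $j\ge1$, and it meets at most $12u(L)$ gaps. If it overlaps the $j$-th gap in length $L_j$, it contains at most
\[
1+4N_jL_j/g_j\le24005+80\,\Delta_jL_j/g_j
\]
slots of that gap.

Over the gaps contained in $J$, the sum of the $\Delta_j$ is at most $u(L)$. For each of the at most two other gaps,
\[
\Delta_jL_j/g_j\le u(g_j)L_j/g_j\le u(L_j)\le u(L).
\]
Thus $J$ contains at most $3\cdot10^5u(L)$ writing steps. By Lemma~\ref{lem:safe}(1), the writing steps whose cells lie among $L$ consecutive cells occupy an interval of length at most $5L$. There are at most $3\cdot10^5u(5L)\le10^7u(L)$ of them.
\end{proof}

\begin{Lemma}\label{lem:write}
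For any data letters $a_1,a_2,\dots$ there is $\xi\in Y$ that has $a_j$ in the cell of $n_j$, has no other data letters, and satisfies $|t_\xi(n_j)-s_j|\le300$ for all $j$.
\end{Lemma}

\begin{proof}
We construct tapes $\xi^j$, blank outside the cells of the writing steps up to $n_j$, with
\[
|t_{\xi^j}(n_j)-s_j|\le1 .
\]
Let $\xi^0$ be blank. All tapes that occur lie in $Y$ by Lemma~\ref{lem:inY}. We use Lemma~\ref{lem:safe}(3) together with the bound $\sum_{d\ge0}(d+1)2^{-d/10}<250$.

Suppose $\xi^{j-1}$ is given. Its letters change the sum $\sum_{n_{j-1}\le i<n_j}\tau_i$ by less than $250$, compared with the blank tape. For the blank tape, this sum is within $\Delta_j+2$ of $s_j-s_{j-1}$. Now write $a_j$ in the cell of $n_j$. This changes the time of step $n_j$ by less than $15$. That time is therefore within $\Delta_j+300$ of $s_j$.

As long as the discrepancy exceeds $1$ in absolute value, write a steering letter of the opposite sign in the cell of the next slot of the $j$-th gap. Each such letter reduces the discrepancy by an amount between $1/20$ and $1/2$. Hence the $N_j$ slots suffice. Call the resulting tape $\xi^j$.

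Let $\xi=\lim\xi^j$. The letters written after $\xi^j$ belong to steps beyond $n_j$. Together they change the time of step $n_j$ by at most $250$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Y'\subset Y$ consist of the tapes whose data letters are at least $1000$ cells apart. For a data letter $a$, define the compact sets
\[
\Lambda_a=\{\varphi^ty_\xi:\ \xi\in Y',\ m\in\{0,1\},\ \xi_m=a,\ t\in[m,m+1]\},\qquad \Lambda_a^+=\varphi^{[0,350]}\Lambda_a .
\]
By Proposition~\ref{prop:tape}(2), $\Lambda_a^+\cap\Lambda_{a'}=\varnothing$ for $a\ne a'$. Put
\[
Z_a=\{z\in\T\times I\times\Lambda_a:\ F^iz\in\T\times I\times\Lambda_a^+\text{ for }0\le i\le700\},\qquad D_a=\Psi^{[-300,300]}\bar Z_a .
\]
The sets $D_a$ are compact.

Suppose $D_a$ meets $D_{a'}$. The roof is at least $0.9$. So, after exchanging $a$ and $a'$ if necessary, there are $z\in Z_a$, $z'\in Z_{a'}$ and $0\le i\le700$ with $\bar z'=\bar F^i\bar z$. Both $z'$ and $F^iz$ have their coordinate $b$ in $I$, so $z'=F^iz$. Thus $\Lambda_a^+$ meets $\Lambda_{a'}$, and $a=a'$.

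Given $f\colon S\to\{1,\dots,K\}$, apply Lemma~\ref{lem:write} with $a_j=f(s_j/\rho)$. The tape $\xi$ lies in $Y'$ by Lemma~\ref{lem:safe}(1). Since $n_j$ is very safe, the steps $n_j,\dots,n_j+700$ are good. So $z_{n_j}(\xi)\in Z_{a_j}$ by Proposition~\ref{prop:machine}(2). Let $x=\bar z_0(\xi)$. For $n=s_j/\rho\in S$ we obtain
\[
T^nx=\Psi^{s_j}x=\Psi^{s_j-t_\xi(n_j)}\bar z_{n_j}(\xi)\in D_{f(n)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
Theorem~\ref{thm:main} gives (3)$\Rightarrow$(2), using a smooth function equal to $a$ on $D_a$. The implication (2)$\Rightarrow$(1) is immediate, and (1)$\Rightarrow$(3) is part of (F1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:se}]
Clearly (3) implies (1) and (2). A $C^1$ map of a compact manifold has finite entropy, so each of (1) and (2) implies (4) by (F1).

Assume (4). Take $S'$ from Lemma~\ref{lem:code}, and apply Theorem~\ref{thm:main} to $S'$ with $K=32$. Let $f\colon S\to\C$ be bounded. After an affine change, its real and imaginary parts lie in $[0,1)$. List their binary digits as functions $f_1,f_2,\dots$ on $S$. Let $g$ be given by the lemma, and choose $x$ with $T^nx\in D_{g(n)}$ for all $n\in S'$.

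Fix $j$. Suppose $n,n'\in S$ and the points $T^nx,T^{n'}x$ are sufficiently close, depending only on $j$. Then for $|i|\le r_j$, the points $T^{n+i}x$ and $T^{n'+i}x$ cannot lie in two different sets $D_a$. By the lemma, $f_j(n)=f_j(n')$. Hence $T^nx\mapsto f(n)$ is a well-defined uniformly continuous function on $\{T^nx:n\in S\}$. It extends to the closure of this set, and then to $X$ by Tietze's theorem. The point $x$ has dense orbit because $T$ is minimal, and $T$ does not depend on $f$.
\end{proof}

\section{Real-analytic systems preserving volume}\label{sec:an}

Let $X_1=\SL/\Gamma$, and let $m$ denote normalized volume on $X_1$ or on $\T\times X_1$. Write $a_t=\operatorname{diag}(e^t,e^{-t})$, and let $k_\theta$ be the rotation matrix of angle $2\pi\theta$. We use two standard properties of the mixing Anosov flow $a_t$ on $X_1$.
\begin{enumerate}[label=(G\arabic*)]
\item For every arc $J$ and every $f\in C(X_1)$, we have $|J|^{-1}\int_Jf(a_tk_\theta y)\,d\theta\to\int f\,dm$ as $t\to\infty$, uniformly in $y$. This follows from mixing by thickening the arc in the weak stable direction, as in \cite{EM}. The uniformity comes from compactness.
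\item Given finitely many nonempty open sets, there is $C$ such that some orbit visits any prescribed finite sequence of them at any prescribed times that are at least $C$ apart. This follows from Bowen's specification theorem \cite{B}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:an}]
Let $\mathcal G$ be the group of maps $(\theta,y)\mapsto(\theta+\alpha,A(\theta)y)$, where $A\colon\T\to\SL$ has entries that extend to entire functions. Topologize it by convergence of $\alpha$ and locally uniform convergence of $A$ on $\C$. It is a Polish group of real-analytic diffeomorphisms preserving $m$.

Let $\mathcal G_0$ be the closure of the set of conjugates of the rotations $R_\alpha(\theta,y)=(\theta+\alpha,y)$. The maps $HR_{p/q}H^{-1}$ with $H(\theta,y)=(\theta,B(\theta)y)$ are dense in $\mathcal G_0$. We show that the required properties hold for a residual set of pairs $(T,y)\in\mathcal G_0\times X_1$, with $x=(0,y)$.

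\emph{Zero entropy.} The condition that $\frac1n\log\sup\|DT^n\|<1/l$ for some $n$ is open, and it holds for conjugates of rotations. So for a residual set of $T$ the derivative grows subexponentially, and the entropy is zero.

\emph{Strict ergodicity.} Fix a continuous function $f$ and $l\in\N$. The condition that $|\int f\,d\nu-\int f\,dm|<1/l$ for all $T$-invariant $\nu$ is open. The map $H_t(\theta,y)=(\theta,a_tk_{q\theta}y)$ commutes with $R_{p/q}$. Hence $HH_tR_\alpha(HH_t)^{-1}$ tends to $HR_{p/q}H^{-1}$ as $\alpha\to p/q$. For irrational $\alpha$, its ergodic measures give $f$ the integrals
\[
\int_\T(f\circ H)(\theta,a_tk_{q\theta}y)\,d\theta,\qquad y\in X_1 .
\]
By (G1), applied on short arcs, these tend uniformly to $\int f\,dm$ as $t\to\infty$. Choosing first $t$ and then $\alpha$, we see that the condition is dense. So for a residual set of $T$ the only invariant measure is $m$. Since $m$ has full support, such a map is minimal.

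\emph{Prescribed values.} Fix one of the given pairs of sequences, and $l\in\N$. Consider the open set of pairs $(T,y)$ such that
\[
\frac1N\sum_{n\le N}|\Phi(T^{s_n}(0,y))-\eps_n|<\frac1l\qquad\text{for some }N\ge l.
\]
We show that it is dense. For $\delta>0$, let
\[
G_\alpha(\theta,y)=(\theta+\alpha,a_{\delta\cos2\pi q\theta}\,y).
\]
If $\alpha$ is irrational, $\delta\cos2\pi q\theta$ is the coboundary of a trigonometric polynomial, so $G_\alpha$ is conjugate to $R_\alpha$ in $\mathcal G$. Taking a limit, we get $T=HG_{p/q}H^{-1}\in\mathcal G_0$. For small $\delta$ this map is close to $HR_{p/q}H^{-1}$, and
\[
T^n(0,y)=\bigl(np/q,\ B(np/q)\,a_{\delta n}B(0)^{-1}y\bigr).
\]

Let $U\subset X_1$ be nonempty and open. Apply (G2) to $B(0)^{-1}U$ and to the $2q$ sets
\[
\{y':\ |\Phi(B(i/q)y')\mp1|<1/(2l)\},\qquad 0\le i<q .
\]
For every $N$ this gives $y\in U$ such that $|\Phi(T^{s_n}(0,y))-\eps_n|<1/(2l)$ for all $2\le n\le N$ with $s_n-s_{n-1}\ge C/\delta$. The other indices have density zero, because $(s_n)$ is spread out. So for large $N$ the pair $(T,y)$ lies in our open set. Baire's theorem completes the proof.
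\end{proof}

\section{Open questions}\label{sec_Qs}\label{sec:q}

Sections~\ref{sec:tape} and~\ref{sec:min} rely on smooth functions with prescribed zero sets. Theorem~\ref{thm:an} avoids them, but controls the orbit only at most times and along a sequence of scales.

\begin{Question}
Is every set of zero Banach density an interpolation set for strictly ergodic real-analytic diffeomorphisms of zero entropy? Is this true at least for the primes?
\end{Question}

We do not arrange for the invariant measure in Theorem~\ref{thm:se} to be a volume.

\begin{Question}
Can the diffeomorphism in Theorem~\ref{thm:se} be chosen to preserve a smooth volume?
\end{Question}

A minimal smooth diffeomorphism of a closed surface has zero entropy by Katok's theorem \cite{K}. By \cite[Theorem 1.8]{KLMPR}, such maps cannot interpolate all binary functions on a set of positive upper Banach density. Hence Theorem~\ref{thm:min} fails in dimension $2$.

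\begin{Question}
What are the smallest dimensions in which Theorems~\ref{thm:se} and~\ref{thm:min} hold?
\end{Question}

\begin{thebibliography}{99}\small
\bibitem{AK} D. V. Anosov and A. B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, \emph{Trans. Moscow Math. Soc.} 23 (1970), 1--35.
\bibitem{B} R. Bowen, Periodic orbits for hyperbolic flows, \emph{Amer. J. Math.} 94 (1972), 1--30.
\bibitem{E} T. Eisner, A polynomial version of Sarnak's conjecture, arXiv:1501.04323.
\bibitem{EM} A. Eskin and C. McMullen, Mixing, counting, and equidistribution in Lie groups, \emph{Duke Math. J.} 71 (1993), 181--209.
\bibitem{FH} A. Fathi and M. Herman, Existence de diff\'eomorphismes minimaux, \emph{Ast\'erisque} 49 (1977), 37--59.
\bibitem{F} H. Furstenberg, Strict ergodicity and transformation of the torus, \emph{Amer. J. Math.} 83 (1961), 573--601.
\bibitem{GW} S. Glasner and B. Weiss, Interpolation sets for subalgebras of $l^\infty(\Z)$, \emph{Israel J. Math.} 44 (1983), 345--360.
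\bibitem{GT} B. Green and T. Tao, The M\"obius function is strongly orthogonal to nilsequences, \emph{Ann. of Math.} 175 (2012), 541--566.
\bibitem{H} M. Herman, Construction d'un diff\'eomorphisme minimal d'entropie topologique non nulle, \emph{Ergodic Theory Dynam. Systems} 1 (1981), 65--76.
\bibitem{KLR} A. Kanigowski, M. Lema\'nczyk and M. Radziwi\l\l, Prime number theorem for analytic skew products, arXiv:2004.01125.
\bibitem{K} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980), 137--173.
\bibitem{KLMPR} A. Koutsogiannis, A. N. Le, J. Moreira, R. Pavlov and F. K. Richter, Interpolation sets for dynamical systems, arXiv:2401.15339. Numbering refers to the version of January 2024.
\bibitem{LS} Z. Lian and R. Shi, A counter-example for polynomial version of Sarnak's conjecture, arXiv:2002.12421.
\bibitem{LT} W. Lin and X. Tian, Realizing prescribed entropy functions by smooth diffeomorphisms of closed manifolds of dimension at least three, arXiv:2608.15825.
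\bibitem{N} S. Newhouse, Continuity properties of entropy, \emph{Ann. of Math.} 129 (1989), 215--235.
\bibitem{P1} R. Pavlov, Some counterexamples in topological dynamics, \emph{Ergodic Theory Dynam. Systems} 28 (2008), 1291--1322.
\bibitem{P2} R. Pavlov, Minimal zero entropy subshifts can be unrestricted along any sparse set, arXiv:2308.08013.
\bibitem{Wil} F. W. Wilson, On the minimal sets of non-singular vector fields, \emph{Ann. of Math.} 84 (1966), 529--536.
\bibitem{Win} A. Windsor, Minimal but not uniquely ergodic diffeomorphisms, \emph{Proc. Sympos. Pure Math.} 69 (2001), 809--824.
\bibitem{Y} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987), 285--300.
\end{thebibliography}

\end{document}
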